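\documentclass[12pt, reqno]{amsart}
\usepackage{amsfonts,amssymb}

\numberwithin{equation}{section}

\theoremstyle{plain}
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}

\newcommand{\CC}{\mathbf{C}}
\newcommand{\ZZ}{\mathbf{Z}}
\newcommand{\GH}{\mathrm{GH}}
\DeclareMathOperator{\tr}{tr}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\sgn}{sgn}

\begin{document}

\title{The $n!$ theorem via balanced commuting matrices}
\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
We prove the $n!$ theorem using only linear algebra and compactness, by
degenerating a free orbit of the symmetric group through solutions of a
single matrix equation.
\end{abstract}

\maketitle

\section{Introduction}

\subsection{The $n!$ theorem}
Fix a partition $\lambda$ of $n\geq 1$. We regard it as a set of $n$ cells
$$\lambda=\{(a_1,b_1),\dots,(a_n,b_n)\}\subseteq \ZZ_{\geq 0}^2$$
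that is closed under decreasing either coordinate. The group $S_n$ acts on
$S=\CC[x_1,\dots,x_n,y_1,\dots,y_n]$ by $w(x_i)=x_{w(i)}$ and
$w(y_i)=y_{w(i)}$. For $f\in S$, write $f(\partial)$ for the corresponding
differential operator with constant coefficients. The
\emph{Garsia-Haiman module} of $\lambda$ is
$$\GH_\lambda=S/\{f\in S \mid f(\partial)\Delta_\lambda=0\},
\quad\text{where}\quad \Delta_\lambda=\det(x_i^{a_j}y_i^{b_j}).$$

\begin{theorem}[Haiman]\label{main}
As a representation of $S_n$, the module $\GH_\lambda$ is regular. In
particular, $\dim\GH_\lambda=n!$.
\end{theorem}

Garsia and Haiman \cite{GaHa} conjectured this as a route to Macdonald
positivity. Haiman \cite{Hai} proved it by showing that the isospectral
Hilbert scheme is Gorenstein, which yields the Procesi bundle. Later
constructions of that bundle use quantization in positive characteristic
\cite{BeKa} or Hodge modules \cite{Gin}. Positivity itself now has
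combinatorial proofs \cite{GGQZ,JJL}, whose results concern the
$(q,t)$-Kostka coefficients rather than the dimension of $\GH_\lambda$.

\subsection{Metrics and orbits}
The closest earlier work is Griffeth's recent proof \cite{Gri2}. He equips an
irreducible module for the rational Cherednik algebra with a Kempf-Ness
metric, and rotates the generators by a quaternion so that they commute. A
positivity argument then finds the socle of the resulting $S$-module. That
proof needs the dimension and classification of the irreducible Cherednik
modules, the Hilbert-Mumford criterion, and the existence and uniqueness
parts of the Kempf-Ness theorem. It also needs a circle action to control a
filtration, and it identifies the associated graded module with
$\GH_\lambda$ through \cite{Gri1} and a characterization due to Haiman.

The proof given here needs none of these, because it works with commuting
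matrices from the start. We take the coordinate functions on a free
$S_n$-orbit in $\CC^{2n}$, viewed as diagonal matrices of size $n!$, and
conjugate them so that they satisfy one equation, \eqref{balanced} below.
The equation keeps the matrices bounded as the orbit shrinks to the origin,
so we may pass to a limit. It also forces the limit to be a cyclic
$S$-module with one-dimensional socle. Since the limit visibly satisfies the
monomial equations of $\lambda$, it is $\GH_\lambda$.

\subsection{Note on the exposition}
All steps are proved, and no cited result is used. Several of the ideas are
borrowed, however. The commutator relations in Theorem \ref{rigid} are those
of \cite[Lemma 2.6]{Gri2}, and our derivation of them from
\eqref{balanced} is a converse to the trace computation in
\cite[Theorem 2.4]{Gri2}. It is also a matrix analog of Verbitsky's theorem
on hyperholomorphic bundles \cite{Ver}. The use of these relations in Lemma
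\ref{socle} follows \cite[Lemma 3.1]{Gri2}, with a Garnir relation in place
of a calculation with contents.

The orbit and its degeneration come from \cite{GaHa}. Moment map equations
for equivariant commuting matrices on a regular representation were studied
by Kronheimer \cite{Kro} and Sardo Infirri \cite{Sar}. Lemma \ref{exist} is
an easy case of King's version \cite{Kin} of the Kempf-Ness theorem
\cite{KeNe}, which we prove by minimizing the norm of the moment map in the
manner of Kirwan \cite{Kir} and Ness \cite{Nes}. Lemma \ref{bound} is a
variant of Henrici's bound on the departure from normality \cite{Hen}.

Finally, the preprint \cite{NAH}, of which we have seen only the title and
part of the bibliography, appears to extend Griffeth's rotation to
quaternionic reflection groups. It may well contain Theorem \ref{rigid}, and
we claim no priority for that statement. Our contribution is the direct
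passage from the orbit to $\GH_\lambda$, and the elementary proof that
results.

\subsection{Use of AI}
This paper was written by Claude, an AI model. It has not been refereed or
formally verified.

\section{Balanced tuples and their commutators}

\subsection{Inner products}
Put $N=n!$ and let $V=\CC S_n$, with the Hermitian inner product for which the
permutations are orthonormal. Inner products are linear in the second
argument. We identify $w\in S_n$ with the unitary operator of left
multiplication by $w$, and give $\End(V)$ the inner product and norm
$$\langle A,B\rangle=\tr(A^*B),\qquad |A|^2=\langle A,A\rangle.$$
Since $\tr(w)=0$ for $w\neq 1$, distinct permutations are orthogonal in
$\End(V)$, and $|w|^2=N$. The letter $s$ always denotes a transposition, so
$s^*=s$.

\begin{lemma}\label{trace}
Let $A,B,C,D,U\in\End(V)$.
\begin{itemize}
\item[(a)] Suppose that in some orthonormal basis $U$ is diagonal with real
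entries $u_1,\dots,u_N$, and $A$ has matrix $(A_{kl})$. Then
$$\langle U,[A,A^*]\rangle=\sum_{k,l}(u_k-u_l)|A_{kl}|^2.$$
\item[(b)] If $B$ commutes with $C$, then
$\langle [A,B^*],[C,D^*]\rangle=\langle [A,C^*],[B,D^*]\rangle$.
\item[(c)] If $s$ commutes with $A$ or with $B$, then
$\langle s,[A,B^*]\rangle=0$.
\end{itemize}
\end{lemma}

\begin{proof}
For (a), the $k$th diagonal entry of $[A,A^*]$ is
$\sum_l(|A_{kl}|^2-|A_{lk}|^2)$. For (b), cyclicity of the trace shows that
$[C^*,\cdot\,]$ is adjoint to $[C,\cdot\,]$. So the left side equals
$-\langle [C^*,[B^*,A]],D^*\rangle$, which is symmetric in $B$ and $C$ because
$B^*$ and $C^*$ commute. For (c), use
$\tr(s[A,B^*])=\tr([s,A]B^*)=\tr(A[B^*,s])$.
\end{proof}

\subsection{Balanced tuples}
By a \emph{tuple} we mean a sequence
$$z=(z_1,\dots,z_{2n})=(p_1,\dots,p_n,q_1,\dots,q_n)$$
of pairwise commuting elements of $\End(V)$ such that $wp_iw^{-1}=p_{w(i)}$
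and $wq_iw^{-1}=q_{w(i)}$ for all $i$ and all $w\in S_n$. A tuple makes $V$
an $S$-module, with $f\in S$ acting by $f(z)$. Define
$$\mu(z)=\sum_{r=1}^{2n}[z_r,z_r^*]\quad\text{and}\quad\theta=-2\sum_s s,$$
where the second sum is over all transpositions. Both operators are
self-adjoint, have trace zero, and commute with $S_n$. We call $z$
\emph{balanced} if
\begin{equation}\label{balanced}
\mu(z)=\theta.
\end{equation}

The following estimate supplies all the compactness we need.

\begin{lemma}\label{bound}
If $z$ is a tuple and every eigenvalue of every $z_r$ has absolute value at
most $n$, then
$$\sum_r|z_r|^2\leq 2n^3N+N^{3/2}|\mu(z)|.$$
\end{lemma}

\begin{proof}
As the $z_r$ commute, there is an orthonormal basis in which all of them are
upper triangular. The diagonal entries are eigenvalues, so they contribute at
most $2n^3N$ to the left side. To bound the other entries, apply Lemma
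\ref{trace}(a) with $u_k=-k$:
$$\sum_r\sum_{k<l}|(z_r)_{kl}|^2\leq\sum_r\sum_{k<l}(l-k)|(z_r)_{kl}|^2
=\langle U,\mu(z)\rangle\leq N^{3/2}|\mu(z)|.$$
The last step is the Cauchy-Schwarz inequality, with $|U|^2\leq N^3$.
\end{proof}

\subsection{Balancing an orbit}
Let $\Omega\subseteq\CC^{2n}$ be the $S_n$-orbit of the point
$(a_1,\dots,a_n,b_1,\dots,b_n)$. It has $N$ elements because the cells of
$\lambda$ are distinct. For $0<\epsilon\leq 1$, let $X_\epsilon$ be the set of
tuples $z$ such that $f(z)=0$ for every $f\in S$ vanishing on
$\epsilon\Omega$. This is a closed subset of $\End(V)^{2n}$. It is non-empty,
since it contains the tuple given on basis vectors $w\in V$ by
$$p_i(w)=\epsilon\, a_{w^{-1}(i)}\,w,\qquad
q_i(w)=\epsilon\, b_{w^{-1}(i)}\,w.$$

If $z\in X_\epsilon$, then $V$ is a module over the ring of functions on the
finite set $\epsilon\Omega$. So $V$ is the direct sum of joint eigenspaces
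for $z$, one for each point of $\epsilon\Omega$. The group $S_n$ permutes
these $N$ spaces transitively, and therefore each is a line. All the
eigenvalues lie between $0$ and $n$, so Lemma \ref{bound} applies to $z$.

\begin{lemma}\label{exist}
Each set $X_\epsilon$ contains a balanced tuple.
\end{lemma}

\begin{proof}
By Lemma \ref{bound}, the continuous function $E(z)=|\mu(z)-\theta|^2$ has
compact sublevel sets in $X_\epsilon$. It therefore attains its minimum at
some $z\in X_\epsilon$. Put $U=\mu(z)-\theta$. Since $U$ commutes with $S_n$,
the sequence $z(\tau)=(e^{\tau U}z_re^{-\tau U})_r$ belongs to $X_\epsilon$
for all real $\tau$. In an orthonormal basis diagonalizing $U$, Lemma
\ref{trace}(a) gives
$$\langle U,\mu(z(\tau))\rangle
=\sum_{r,k,l}(u_k-u_l)\,e^{2\tau(u_k-u_l)}\,|(z_r)_{kl}|^2.$$
Differentiating at the minimum, we find
$$0=\frac{d}{d\tau}\Big|_{\tau=0}E(z(\tau))
=2\,\frac{d}{d\tau}\Big|_{\tau=0}\langle U,\mu(z(\tau))\rangle
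=4\sum_r|[U,z_r]|^2.$$
Thus $U$ commutes with every $z_r$, and so acts by a scalar on each of the $N$
joint eigenlines. These scalars are equal because $U$ commutes with $S_n$, and
they are zero because $\tr(U)=0$.
\end{proof}

\subsection{Shrinking the orbit}
We now let $\epsilon$ tend to zero.

\begin{theorem}\label{limit}
There is a balanced tuple such that
\begin{equation}\label{monomials}
p_i^aq_i^b=0\quad\text{for all $1\leq i\leq n$ and all
$(a,b)\in\ZZ_{\geq0}^2\setminus\lambda$.}
\end{equation}
\end{theorem}

\begin{proof}
For each $\epsilon$, choose a balanced tuple in $X_\epsilon$. By Lemma
\ref{bound} these tuples are bounded independently of $\epsilon$, so they
converge along some sequence $\epsilon\to0$. The limit is again a balanced
tuple, since the defining conditions are closed.

If $(a,b)\notin\lambda$, then every cell $(a_j,b_j)$ has $a_j<a$ or $b_j<b$.
Hence the polynomial
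$$\prod_{k=0}^{a-1}(x_i-k\epsilon)\prod_{l=0}^{b-1}(y_i-l\epsilon)$$
vanishes on $\epsilon\Omega$, and so on our tuple in $X_\epsilon$. In the
limit this is \eqref{monomials}.
\end{proof}

\subsection{The commutators of a balanced tuple}
The single equation \eqref{balanced} implies many others. For
$J\subseteq\{1,\dots,n\}$, put
$$p_J=\sum_{i\in J}p_i,\qquad q_J=\sum_{i\in J}q_i,\qquad
T_J=\sum_{i\in J,\ j\notin J}(ij).$$

\begin{theorem}\label{rigid}
If $z$ is balanced, then $[p_J,p_J^*]+[q_J,q_J^*]=-T_J$ for every $J$.
\end{theorem}

\begin{proof}
Put $C_{ij}=[p_i,p_j^*]+[q_j,q_i^*]$, so that $\sum_iC_{ii}=\theta$. We will
bound $\sum_{i,j}|C_{ij}|^2$ from above, and then show that the components of
the $C_{ij}$ along the transpositions already attain the bound.

Let $P=\sum_i[p_i,p_i^*]$ and $Q=\sum_i[q_i,q_i^*]$. For commuting $A$ and
$B$, Lemma \ref{trace}(b) gives
$|[A,B^*]|^2=\langle[A,A^*],[B,B^*]\rangle$. Therefore
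$$\sum_{i,j}|[p_i,p_j^*]|^2=|P|^2,\quad
\sum_{i,j}|[q_j,q_i^*]|^2=|Q|^2,\quad
\sum_{i,j}|[p_i,q_j^*]|^2=\langle P,Q\rangle.$$
Lemma \ref{trace}(b) also controls the cross terms:
$$2\,\mathrm{Re}\,\langle[p_i,p_j^*],[q_j,q_i^*]\rangle
=2\,\mathrm{Re}\,\langle[p_i,q_j^*],[p_j,q_i^*]\rangle
\leq|[p_i,q_j^*]|^2+|[p_j,q_i^*]|^2.$$
Summing over $i$ and $j$, and using $P+Q=\theta$, we obtain
\begin{equation}\label{upper}
\sum_{i,j}|C_{ij}|^2\leq|P|^2+|Q|^2+2\langle P,Q\rangle
=|\theta|^2=4N\binom n2.
\end{equation}

For a transposition $s=(kl)$ with $k<l$, set $\alpha_s(k)=1$,
$\alpha_s(l)=-1$, and $\alpha_s(i)=0$ for all other $i$. The operators
$$p_i-\tfrac12\alpha_s(i)(p_k-p_l)\quad\text{and}\quad
q_i-\tfrac12\alpha_s(i)(q_k-q_l)$$
commute with $s$. By Lemma \ref{trace}(c), in computing
$\langle s,C_{ij}\rangle$ we may therefore replace each $p_i$ by
$\frac12\alpha_s(i)(p_k-p_l)$, and likewise for each $q_i$. It follows that
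$$\langle s,C_{ij}\rangle=\gamma_s\,\alpha_s(i)\alpha_s(j)$$
for a number $\gamma_s$ independent of $i$ and $j$. Taking $j=i$ and summing
over $i$ gives $2\gamma_s=\langle s,\theta\rangle=-2N$. So the orthogonal
projection of $C_{ij}$ onto the span of the transpositions is
$$\Theta_{ij}=-\sum_s\alpha_s(i)\alpha_s(j)\,s,$$
and
$$\sum_{i,j}|\Theta_{ij}|^2=N\sum_s\Big(\sum_i\alpha_s(i)^2\Big)^2
=4N\binom n2.$$
Since $|C_{ij}|^2=|\Theta_{ij}|^2+|C_{ij}-\Theta_{ij}|^2$, the bound
\eqref{upper} forces $C_{ij}=\Theta_{ij}$ for all $i$ and $j$.

Now sum over $i,j\in J$. The $C_{ij}$ add up to $[p_J,p_J^*]+[q_J,q_J^*]$.
The $\Theta_{ij}$ add up to $-T_J$, because $(\sum_{i\in J}\alpha_s(i))^2$ is
$1$ if $s$ occurs in $T_J$ and is $0$ otherwise.
\end{proof}

\section{The limit module and the proof of the $n!$ theorem}

\subsection{The generator and the socle}
Fix a tuple $z$ as in Theorem \ref{limit}, and use it to make $V$ an
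$S$-module. The $z_r$ are nilpotent by \eqref{monomials}, since $(n,0)$ and
$(0,n)$ are not cells of $\lambda$. The vectors
$$t=\sum_{w\in S_n}w\quad\text{and}\quad\delta=\sum_{w\in S_n}\sgn(w)\,w$$
span the only trivial and sign subrepresentations of $V$.

\begin{lemma}\label{cut}
Let $M$ be an irreducible unitary representation of $S_n$. If
$\langle v,T_Jv\rangle\geq0$ for all $J$ and all $v\in M$, then $M$ is
trivial. If $\langle v,T_Jv\rangle\leq0$ for all $J$ and all $v\in M$, then
$M$ is the sign representation.
\end{lemma}

\begin{proof}
Write $S_J\subseteq S_n$ for the group of permutations of $J$. Choose $J$ as
large as possible such that $S_J$ fixes some non-zero $v\in M$. For
$j\notin J$, the identity and the transpositions $(ij)$ with $i\in J$
represent the left cosets of $S_J$ in $S_{J\cup\{j\}}$. So the vector
$v+\sum_{i\in J}(ij)v$ is fixed by $S_{J\cup\{j\}}$, and is zero by the choice
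of $J$. Summing over $j\notin J$ gives $T_Jv=-(n-|J|)v$. Under the first
hypothesis this forces $|J|=n$, so $M$ is trivial. Tensoring with the sign
representation negates each $T_J$, which gives the second assertion.
\end{proof}

\begin{lemma}\label{socle}
Every non-zero $S$-submodule of $V$ contains $\delta$, and $t$ generates $V$
as an $S$-module.
\end{lemma}

\begin{proof}
The subspaces $K=\bigcap_r\ker z_r$ and $K'=\bigcap_r\ker z_r^*$ are
$S_n$-stable. By Theorem \ref{rigid},
$$\langle v,T_Jv\rangle=|p_Jv|^2+|q_Jv|^2-|p_J^*v|^2-|q_J^*v|^2$$
for all $v\in V$. This is at most $0$ on $K$ and at least $0$ on $K'$.
Applying Lemma \ref{cut} to the irreducible summands of $K$ and $K'$ shows
that $K\subseteq\CC\delta$ and $K'\subseteq\CC t$.

Commuting nilpotent operators on a non-zero space have a non-zero common
kernel. Hence every non-zero subspace stable under the $z_r$ contains
$\delta$, and every non-zero subspace stable under the $z_r^*$ contains $t$.
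The orthogonal complement of $S\cdot t$ is stable under the $z_r^*$ and does
not contain $t$, so it is zero.
\end{proof}

\subsection{The determinant $\Delta_\lambda$}
It remains to compute the annihilator of $t$.

\begin{theorem}\label{iso}
The map $f\mapsto f(z)t$ induces an $S_n$-equivariant isomorphism of
$S$-modules $\GH_\lambda\cong V$.
\end{theorem}

\begin{proof}
The map is equivariant because $t$ is $S_n$-invariant, and it is surjective
by Lemma \ref{socle}. To find its kernel, we compare the linear functionals
$$\phi(f)=\langle\delta,f(z)t\rangle\quad\text{and}\quad
\psi(f)=(f(\partial)\Delta_\lambda)(0).$$

Let $m=\prod_jx_j^{a_j}y_j^{b_j}$, so that
$\Delta_\lambda=\sum_w\sgn(w)\,w(m)$. Then
$\psi(w(m))=\sgn(w)\prod_ja_j!\,b_j!$, and $\psi$ vanishes on every other
monomial.

On the other hand, $\phi(w(f))=\sgn(w)\phi(f)$ for all $f$ and $w$. So $\phi$
vanishes on a monomial $\prod_ix_i^{c_i}y_i^{d_i}$ if two of the pairs
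$(c_i,d_i)$ are equal. By \eqref{monomials}, it also vanishes if one of these
pairs lies outside $\lambda$. The only remaining monomials are the $w(m)$,
and $\phi(w(m))=\sgn(w)\phi(m)$. Thus $\phi$ is a scalar multiple of $\psi$.
The scalar is non-zero because $\delta\in S\cdot t$.

Finally, for $f\in S$ we have
\begin{align*}
f(z)t=0\ &\Longleftrightarrow\ \phi(gf)=0\ \text{ for all $g\in S$}\\
&\Longleftrightarrow\ \psi(gf)=0\ \text{ for all $g\in S$}\\
&\Longleftrightarrow\ f(\partial)\Delta_\lambda=0.
\end{align*}
The first equivalence holds because the submodule generated by $f(z)t$ either
is zero or contains $\delta$. The last holds because a polynomial is zero
exactly when all of its derivatives vanish at the origin.
\end{proof}

Since $V$ is the regular representation of $S_n$, Theorem \ref{main} follows.

\end{document}
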